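\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newcommand{\R}{\mathbf{R}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\diver}{\operatorname{div}}
\newcommand{\sgn}{\operatorname{sgn}}

\title{The Hardy constant of a simply connected planar domain\\ is greater than $1/8$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that every simply connected domain $\Omega\subsetneq\R^2$ satisfies
\[
\int_\Omega|\nabla u|^2dx\geq\frac18\int_\Omega\frac{u^2}{\dist(x,\partial\Omega)^2}\,dx\,,\qquad u\in C_c^\infty(\Omega).
\]
This doubles the constant $1/16$ that Ancona derived in 1986 from Koebe's theorem. The slit plane shows that the constant cannot exceed $c_{2\pi}\cong0.2054$. The proof replaces Koebe's theorem by a count of critical points, of the kind recently used for Brennan's conjecture. The count is applied to the distance to the boundary in a conformal metric built from the ground state of the Hardy quotient. Weighted $L^p$ inequalities and Rellich inequalities of all orders follow.
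\end{abstract}

\section{Introduction}

Let $\Omega\subsetneq\R^N$ be a domain and let $d(x)=\dist(x,\partial\Omega)$. The Hardy constant $H(\Omega)$ is the largest $c\geq0$ such that
\begin{equation}\label{hardy}
\int_\Omega|\nabla u|^2dx\geq c\int_\Omega\frac{u^2}{d^2}\,dx\,,\qquad\text{for all }u\in C_c^\infty(\Omega).
\end{equation}
It equals $1/4$ for a half-space and for every convex domain, and it is at least $1/4$ whenever $\Delta d\leq0$ in the sense of distributions \cite{bft}. For $N\geq3$ it can be arbitrarily small even among Lipschitz domains \cite{da}.

In the plane, topology alone gives a lower bound. Ancona \cite{an} proved that $H(\Omega)\geq1/16$ if $\Omega$ is simply connected. His argument transplants the Hardy inequality of the half-plane by a conformal map and then uses Koebe's one-quarter theorem to compare the conformal radius with $d$. This raises the problem of finding
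\[
H^*=\inf\{H(\Omega):\ \Omega\subsetneq\R^2\text{ simply connected}\};
\]
see \cite{ban} and \cite[Problem 1]{ba}.

Much of the later work concerns special classes of domains. Laptev and Sobolev \cite{ls} obtained $H(\Omega)\geq\pi^2/(4\beta^2)$ when every boundary point is the vertex of a sector of angle $\beta\in[\pi,2\pi]$ containing $\Omega$. Davies \cite{da} studied the Hardy constant $c_\beta$ of the sector itself and found $c_{2\pi}\cong0.2054$ for the slit plane. Barbatis and Tertikas described $c_\beta$ analytically, and showed that it is also the Hardy constant of a quadrilateral with non-convex angle $\beta$ \cite{bt1} and of several other families of non-convex domains \cite{bt2}. For the whole class, the review \cite{ba} records the bounds
\[
\frac1{16}\leq H^*\leq c_{2\pi}
\]
and asks for a narrower interval. We know of no better lower bound in the literature. Our main result is the following.

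\begin{theorem}\label{thm1}
Let $\Omega\subsetneq\R^2$ be a simply connected domain. Then
\[
\int_\Omega|\nabla u|^2dx\geq\frac18\int_\Omega\frac{u^2}{d^2}\,dx\,,\qquad\text{for all }u\in C_c^\infty(\Omega).
\]
Moreover $H^*>1/8$.
\end{theorem}

Thus $H^*$ is located within a factor $1.65$, and the Hardy constant of any simply connected domain is more than half that of a convex one. The theorem also improves the bound of \cite{ls} for all $\beta>\sqrt2\,\pi$, without the cone condition. We do not determine the exact value of $H^*$.

Koebe's estimate is attained along the whole axis of the slit plane, so it cannot be improved pointwise, and we do not use it. Simple connectivity enters instead through the following fact: if $\rho$ vanishes on the boundary and $\log\rho$ is superharmonic, then the superlevel sets of $\rho(x)/|x-a|$ have no holes. Counting the critical points of this function and integrating over $a\in\R^2$ gives an integral inequality for $\rho$. The count comes from OpenAI's work on Brennan's conjecture \cite{oa1,oa2}, where it is carried out for a power of the height function of the half-plane, transplanted by a conformal map; see also \cite{bips}. Lemma \ref{lem:count} below is a version of it for a general $\rho$.

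The new point is the choice of $\rho$. Let $v$ be the ground state of the Hardy quotient on a subdomain, and let $\Theta$ be the distance to the boundary of that subdomain in the metric $v^2|dx|$. This metric has non-negative curvature, so $\rho=\Theta^{1/3}$ is admissible. Moreover the eikonal equation $|\nabla\Theta|=v^2$ turns the resulting cubic inequality into
\[
\int v\,\nabla v\cdot\frac{\nabla\Theta}{\Theta}\,dx\geq\frac29\int v^2\,\frac{|\nabla\Theta|^2}{\Theta^2}\,dx .
\]
It remains to compare $|\nabla\Theta|/\Theta$ with $1/d$. We do this in an averaged sense, by testing the superharmonic function $\log(dv)$ against an explicit function of the ratio of these two quantities.

Theorem \ref{thm1} has the following two consequences. The first concerns weighted $L^p$ inequalities.

\begin{theorem}\label{thm2}
Let $\Omega\subsetneq\R^2$ be a simply connected domain and let $p\geq2$, $\alpha\geq2$. Then for all $u\in C_c^\infty(\Omega)$,
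\[
\int_\Omega\frac{|\nabla u|^p}{d^{\alpha-p}}\,dx\geq\bigg(\frac{(\alpha-2)^2+\frac12}{p^2}\bigg)^{p/2}\int_\Omega\frac{|u|^p}{d^\alpha}\,dx .
\]
\end{theorem}

For $\alpha>2$ the same inequality without the term $\frac12$ holds on arbitrary planar domains \cite{av1}. The second consequence is a Rellich inequality. For odd $m$ we write $|\Delta^{m/2}u|$ for $|\nabla\Delta^{(m-1)/2}u|$.

\begin{theorem}\label{thm3}
Let $\Omega\subsetneq\R^2$ be a simply connected domain and let $m\geq1$ be an integer. Then for all $u\in C_c^\infty(\Omega)$,
\[
\int_\Omega|\Delta^{m/2}u|^2dx\geq\prod_{k=0}^{m-1}\Big(k^2+\frac18\Big)\int_\Omega\frac{u^2}{d^{2m}}\,dx .
\]
\end{theorem}

For $m=2$ the constant is $9/64$, a quarter of the sharp constant $9/16$ for convex domains \cite{ow}. Estimates of this type that rest on Ancona's constant can be found in \cite{av2}.

Section \ref{sec:aux} contains three lemmas. Theorem \ref{thm1} is proved in Section \ref{sec:main}, and Theorems \ref{thm2} and \ref{thm3} in Sections \ref{sec:lp} and \ref{sec:rellich}.

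\section{Auxiliary results}\label{sec:aux}

We begin with the count of critical points.

\begin{lemma}\label{lem:count}
Let $D\subset\R^2$ be a bounded simply connected domain with smooth boundary. Let $\rho\in C^\infty(\overline D)$ be positive in $D$ and zero on $\partial D$, and assume that $\Delta\log\rho\leq0$ in $D$. Then
\begin{equation}\label{cubic}
\frac13\int_D|\nabla\rho|^3dx\leq\int_D\rho\,|\nabla\rho|\,(-\Delta\rho)\,dx .
\end{equation}
\end{lemma}
{\em Proof.} We set $s=|\nabla\rho|$ and $D'=\{x\in D:s(x)>0\}$. On $D'$ let $\nu=\nabla\rho/s$, let $\tau$ be the unit vector obtained by rotating $\nu$ through $\pi/2$, and let $\rho_{\nu\nu}$, $\rho_{\tau\tau}$ be the diagonal entries of the Hessian $\nabla^2\rho$ in this frame. We define
\[
G(x)=x-\frac{\rho\,\nabla\rho}{|\nabla\rho|^2}\,,\qquad x\in D'.
\]
With the reflection $R=I-2\nu\otimes\nu$, the derivative of $G$ and its determinant are
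\begin{equation}\label{jac}
G'=\tau\otimes\tau-\frac{\rho}{s^2}\,R\,\nabla^2\rho\,,\qquad
J:=\det G'=\frac{\rho\,\rho_{\nu\nu}}{s^2}-\frac{\rho^2\det\nabla^2\rho}{s^4}\,.
\end{equation}

\medskip\noindent
{\bf Claim.} For every $t>0$,
\begin{equation}\label{claim}
\int_{\{s>t\}}J\,dx\leq0 .
\end{equation}
{\em Proof of Claim.} Let $a\in\R^2\setminus\partial D$ be a regular value of $G$. By Sard's theorem almost every $a$ has this property. The function
\[
\Psi(x)=\log\rho(x)-\log|x-a|
\]
is superharmonic in $D\setminus\{a\}$. Its critical points are the solutions of $\nabla\rho/\rho=(x-a)/|x-a|^2$, that is, the points $x\in D'$ with $G(x)=a$. At such a point $x-a=(\rho/s)\nu$, and therefore
\[
\Psi=\log s\,,\qquad\nabla^2\Psi=\frac{\nabla^2\rho}{\rho}-\frac{s^2}{\rho^2}\,\tau\otimes\tau .
\]
Comparing with (\ref{jac}) we find $G'=-(\rho/s)^2R\,\nabla^2\Psi$, so that
\[
J=-(\rho/s)^4\det\nabla^2\Psi .
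\]
Hence every critical point is non-degenerate, and $\nabla\Psi$ has index $-\sgn J$ there.

The set $S_t=\{x\in D:\rho(x)\geq t|x-a|\}$ is a compact subset of $D$. If $a\in D$, then $S_t$ contains a neighbourhood of $a$, and $|\nabla\Psi|\to\infty$ at $a$. Thus $S_t$ contains only finitely many critical points, and we can choose $t'>t$ so that $\Psi$ has no critical value in $(\log t,\log t']$. Then $S:=S_{t'}$ is a compact surface with smooth boundary, possibly empty. The critical points in $S$ are exactly those with $s>t$.

Suppose that $\R^2\setminus S$ has a bounded component $Q$. The set $\R^2\setminus D$ is connected, unbounded and disjoint from $S$, so $\overline Q\subset D\setminus\{a\}$. But $\Psi<\log t'$ in $Q$ and $\Psi=\log t'$ on $\partial Q$, contrary to the minimum principle. Hence all components of $S$ are discs, and the Euler characteristic of $S$ satisfies $\chi(S)\geq\mathbf 1_D(a)$.

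The vector field
\[
|x-a|^2\nabla\Psi=|x-a|^2\nabla\log\rho-(x-a)
\]
is smooth on $S$ and points inwards along $\partial S$. Its zeros are the critical points of $\Psi$ and, if $a\in D$, the point $a$, where the index is $+1$. The Poincar\'e--Hopf theorem \cite{mi} now gives
\[
\sum_{G(x)=a,\ s(x)>t}\sgn J(x)=\mathbf 1_D(a)-\chi(S)\leq0 .
\]
Since $J$ is bounded on $\{s>t\}$, the area formula shows that the integral of the left-hand side over $a\in\R^2$ is $\int_{\{s>t\}}J\,dx$. This proves the Claim.

\medskip
For $t>0$ we have $s^3\mathbf 1_{\{s>t\}}=t^3\mathbf 1_{\{s>t\}}+\int_t^\infty3r^2\mathbf 1_{\{s>r\}}dr$. Hence (\ref{jac}) and (\ref{claim}) imply
\begin{equation}\label{c1}
\int_{\{s>t\}}\Big(\rho\,s\,\rho_{\nu\nu}-\frac{\rho^2\det\nabla^2\rho}{s}\Big)dx\leq0 .
\end{equation}
To remove the determinant we use the cofactor matrix $M=(\Delta\rho)I-\nabla^2\rho$. Its rows are divergence free, $M\,\nabla^2\rho=(\det\nabla^2\rho)I$ and $\nu\cdot M\nu=\rho_{\tau\tau}$. With $k(s)=(s-t)_+/s^2$ we therefore have, almost everywhere,
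\begin{align*}
\diver\big(\rho^2k(s)M\nabla\rho\big)&=\rho^2\big(2k(s)+sk'(s)\big)\det\nabla^2\rho+2\rho\,s^2k(s)\rho_{\tau\tau}\\
&=\mathbf 1_{\{s>t\}}\Big(\frac{\rho^2\det\nabla^2\rho}{s}+2\rho\,(s-t)\rho_{\tau\tau}\Big).
\end{align*}
The vector field on the left is Lipschitz on $\overline D$ and vanishes on $\partial D$, so this expression has integral zero. Adding that integral to (\ref{c1}) and letting $t\to0$ we obtain
\begin{equation}\label{c2}
\int_{D'}\rho\,s\,(\rho_{\nu\nu}+2\rho_{\tau\tau})\,dx\leq0 .
\end{equation}
On the other hand, the divergence theorem applied to $\rho\,s\nabla\rho$ gives
\begin{equation}\label{c3}
\int_Ds^3dx+\int_{D'}\rho\,s\,(2\rho_{\nu\nu}+\rho_{\tau\tau})\,dx=0 .
\end{equation}
The sum of (\ref{c2}) and (\ref{c3}) is (\ref{cubic}). \hfill$\Box$

\medskip
For the next lemma let $U\subset\R^2$ be a bounded domain with smooth boundary and let $\delta(x)=\dist(x,\partial U)$. We consider a function $v\in C^2(\overline U)$ such that, for some $C>0$,
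\begin{equation}\label{v}
C^{-1}\delta\leq v\leq C\delta\quad\text{and}\quad\Delta\log v\leq0\qquad\text{in }U.
\end{equation}
We define
\begin{equation}\label{theta}
\Theta(x)=\inf_\gamma\int_\gamma v^2\,|dx|\,,\qquad x\in\overline U,
\end{equation}
where the infimum is over all rectifiable curves in $\overline U$ joining $\partial U$ to $x$.

\begin{lemma}\label{lem:theta}
{\rm(i)} The function $\Theta$ is locally Lipschitz in $U$ and $|\nabla\Theta|=v^2$ almost everywhere. Moreover $C_1^{-1}\delta^3\leq\Theta\leq C_1\delta^3$ for some $C_1>0$.

{\rm(ii)} The function $\log\Theta$ is superharmonic in $U$.
\end{lemma}
{\em Proof.} (i) If the segment $[x,y]$ lies in $U$, then $|\Theta(x)-\Theta(y)|\leq\int_{[x,y]}v^2|dx|$. So $\Theta$ is locally Lipschitz and $|\nabla\Theta|\leq v^2$ a.e. For $r<\delta(x)$ every admissible curve crosses $\partial B_r(x)$, hence
\[
\Theta(x)\geq\min_{\partial B_r(x)}\Theta+r\inf_{B_r(x)}v^2 .
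\]
This gives $|\nabla\Theta|\geq v^2$ at points of differentiability. The upper bound on $\Theta$ follows by using the segment from a nearest boundary point. The lower bound follows from $v^2\geq C^{-2}\delta^2$, since $\delta$ is $1$-Lipschitz.

(ii) This is the Laplacian comparison theorem in non-negative curvature. As our metric degenerates on $\partial U$, we give a direct proof by upper barriers, in the manner of Calabi \cite{ca}.

For small $\epsilon>0$ let $\Theta_\epsilon$ be the distance from the set $\{v\leq\epsilon\}$ in the metric $v^2|dx|$. On $\{v>\epsilon\}$ we have
\[
\Theta_\epsilon\leq\Theta\leq\Theta_\epsilon+\max_{\{v\leq\epsilon\}}\Theta ,
\]
so $\Theta_\epsilon\to\Theta$ locally uniformly in $U$. It is thus enough to prove that $\log\Theta_\epsilon$ is superharmonic in $\{v>\epsilon\}$.

We use complex notation and set $\phi=\log v^2$. Fix $z_0$ with $v(z_0)>\epsilon$ and let $L=\Theta_\epsilon(z_0)$. There is a shortest curve $\gamma:[0,L]\to\{v\geq\epsilon\}$ from $\{v=\epsilon\}$ to $z_0$. Parametrized by its length in the metric, it is of class $C^3$ and satisfies
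\begin{equation}\label{geo}
e^{\phi(\gamma)}|\gamma'|=1\,,\qquad\gamma''+2\phi_z(\gamma)(\gamma')^2=0 .
\end{equation}
Let $V(t)=t\gamma'(t)/(L\gamma'(L))$. For small complex $\zeta$ the curve $\gamma+\zeta V$ joins $\gamma(0)$ to $z_0+\zeta$, and its length is
\[
\ell(\zeta)=\int_0^Le^{f(t,\zeta)}dt\,,\qquad f(t,\zeta)=\phi(\gamma+\zeta V)+\log|\gamma'+\zeta V'| .
\]
We have $f(t,0)=0$ and $\Delta_\zeta f=|V|^2\Delta\phi\leq0$. By (\ref{geo}),
\[
2\,\partial_\zeta f(t,0)=2\phi_z(\gamma)V+\frac{V'}{\gamma'}=\frac1{L\gamma'(L)}\,,
\]
which does not depend on $t$. It follows that at $\zeta=0$
\[
\Delta\log\ell=\frac1L\int_0^L\big(\Delta_\zeta f+|\nabla_\zeta f|^2\big)dt-\Big|\frac1L\int_0^L\nabla_\zeta f\,dt\Big|^2=\frac1L\int_0^L\Delta_\zeta f\,dt\leq0 .
\]
Now $\Theta_\epsilon(z_0+\zeta)\leq\ell(\zeta)$, with equality at $\zeta=0$. So the continuous function $\log\Theta_\epsilon$ is touched from above, at every point, by a $C^2$ function whose Laplacian at that point is non-positive. It is therefore superharmonic. \hfill$\Box$

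\medskip
The last lemma is elementary. For $n>0$ we define
\begin{equation}\label{bq}
b(n)=\frac{(2-n)_+^2}{3n}\,,\qquad q(n)=-nb'(n)=\frac{(4-n^2)_+}{3n}\,.
\end{equation}
Note that $b\in C^1(0,\infty)$, that $b\geq0$, and that $b=0$ on $[2,\infty)$.

\begin{lemma}\label{lem:alg}
Let $e,\xi,\eta\in\R^2$ with $|e|=1$ and $n:=|\eta|>0$, and write $b=b(n)$, $q=q(n)$. Then
\[
F(e,\xi,\eta):=\frac{3-b}{8}-(3-b+2q)|\xi|^2+\xi\cdot\big[(2b-3q)e+(2+q)\eta\big]+q(\eta\cdot e-1)-\frac49n^2
\]
satisfies $F(e,\xi,\eta)\leq-1/2592$.
\end{lemma}
{\em Proof.} If $n\geq2$, then $b=q=0$ and
\[
F=\frac38-3|\xi|^2+2\xi\cdot\eta-\frac49n^2\leq\frac38-\frac{n^2}9\leq-\frac5{72}\,.
\]
Assume now that $0<n<2$. Then
\[
A:=3-b+2q=\frac{4+13n-3n^2}{3n}>0 .
\]
Maximizing over $\xi$ we obtain
\[
F\leq\frac{3-b}8+\frac{|(2b-3q)e+(2+q)\eta|^2}{4A}+q(\eta\cdot e-1)-\frac49n^2 .
\]
For fixed $n$ the right-hand side is an affine function of $\eta\cdot e$, with slope
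\[
\frac{(2b-3q)(2+q)+2Aq}{2A}=\frac{4b+q^2}{2A}\geq0 .
\]
Hence it is largest when $\eta=ne$. Since $2b-3q+(2+q)n=-(n^3-11n^2+4n+4)/(3n)$, this gives
\begin{align}
F&\leq\frac{13n-4-n^2}{24n}+\frac{(n^3-11n^2+4n+4)^2}{12n(4+13n-3n^2)}+\frac{(4-n^2)(n-1)}{3n}-\frac49n^2\nonumber\\
&=-\frac{P}{72n(4+13n-3n^2)}\,,\label{FP}
\end{align}
where
\[
P=(56n^3-21n^2-135n+108)(4+13n-3n^2)-6(n^3-11n^2+4n+4)^2 .
\]
The denominator in (\ref{FP}) is at most $72\cdot2\cdot18=2592$, so it suffices to show that $P\geq1$. In terms of $y=n-1$,
\[
P=88-430y+429y^2+424y^3-253y^4-72y^5-6y^6 .
\]
For $-1\leq y\leq0$ we have
\[
P\geq88+(430-424)|y|+(429-253-6)y^2\geq88 .
\]
For $0\leq y\leq1$ we have
\begin{align*}
P&\geq88-430y+429y^2+424y^3-331y^4\\
&=(1-3y)^2(30+22y-37y^2)+(58-272y+328y^2)+4y^3+2y^4 .
\end{align*}
Here $30+22y-37y^2\geq15$ and $58-272y+328y^2\geq58-\frac{136^2}{328}>1$. The lemma follows. \hfill$\Box$

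\section{Proof of Theorem 1}\label{sec:main}

We first combine Lemmas \ref{lem:count} and \ref{lem:theta}. The resulting inequality is the one through which simple connectivity acts on the Hardy quotient.

\begin{proposition}\label{prop}
Let $U\subset\R^2$ be a bounded simply connected domain with smooth boundary. Let $v\in C^2(\overline U)$ satisfy (\ref{v}) and let $\Theta$ be given by (\ref{theta}). Then
\begin{equation}\label{key}
\int_Uv\,\nabla v\cdot\frac{\nabla\Theta}{\Theta}\,dx\geq\frac29\int_Uv^2\,\frac{|\nabla\Theta|^2}{\Theta^2}\,dx .
\end{equation}
\end{proposition}
{\em Proof.} We set
\[
\rho=\Theta^{1/3},\qquad h=\log\rho\,,\qquad g=\frac{v^2}{3\rho^2}\,.
\]
By Lemma \ref{lem:theta}, $\rho$ is comparable to $\delta$, the function $g$ is continuous and bounded in $U$, and $|\nabla\rho|=g$ a.e. In particular both integrands in (\ref{key}) are bounded. Moreover $\mu=-\Delta h$ is a non-negative Radon measure in $U$. Since $\rho$ need not be smooth, we apply Lemma \ref{lem:count} to an approximation.

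Fix $0<t<\max\rho$ and let $W=\{\rho>t/2\}$, so that $\overline W\subset U$. For small $\epsilon$ the standard mollification $h_\epsilon$ of $h$ is smooth near $\overline W$, and $\mu_\epsilon=-\Delta h_\epsilon\geq0$ there. Let $\rho_\epsilon=e^{h_\epsilon}$. Then $\rho_\epsilon\to\rho$ uniformly on $\overline W$ and $\nabla\rho_\epsilon\to\nabla\rho$ a.e. We choose regular values $t_\epsilon$ of $\rho_\epsilon$ with $t_\epsilon\to t$, and we set
\[
D_\epsilon=\{x\in W:\rho_\epsilon(x)>t_\epsilon\}\,,\qquad\sigma=\rho_\epsilon-t_\epsilon .
\]
For small $\epsilon$ the set $D_\epsilon$ has smooth boundary and lies in the compact subset $\{\rho\geq3t/4\}$ of $W$.

The components of $D_\epsilon$ are simply connected. Indeed, the interior of a Jordan curve in $D_\epsilon$ lies in $U$. It then lies in $W$ by the minimum principle for $h$, and in $D_\epsilon$ by the minimum principle for $h_\epsilon$. Furthermore
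\[
-\Delta\sigma=\rho_\epsilon\mu_\epsilon-\frac{|\nabla\rho_\epsilon|^2}{\rho_\epsilon}\,,\qquad
-\sigma^2\Delta\log\sigma=\sigma\rho_\epsilon\mu_\epsilon+\frac{t_\epsilon}{\rho_\epsilon}|\nabla\rho_\epsilon|^2\geq0\qquad\text{in }D_\epsilon .
\]
Lemma \ref{lem:count}, applied to $\sigma$ on each component, therefore yields
\begin{equation}\label{appr}
\int_{D_\epsilon}\Big(\frac43-\frac{t_\epsilon}{\rho_\epsilon}\Big)|\nabla\rho_\epsilon|^3dx\leq\int_W(\rho_\epsilon-t_\epsilon)_+\,\rho_\epsilon\,|\nabla\rho_\epsilon|\,\mu_\epsilon\,dx .
\end{equation}

Now $|\nabla h_\epsilon|$ is bounded by the mollification of the continuous function $g/\rho$. Hence $|\nabla\rho_\epsilon|\leq g_\epsilon$, where the $g_\epsilon$ are continuous and converge to $g$ uniformly on $\overline W$. Also $\mu_\epsilon\,dx\to\mu$ weakly. It follows that the upper limit of the right-hand side of (\ref{appr}) is at most
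\[
\int_U(\rho-t)_+\,\rho\,g\,d\mu=\frac13\int_U\Big(1-\frac t\rho\Big)_+v^2\,d\mu .
\]
The last integrand is Lipschitz and compactly supported in $U$, so we may integrate by parts. Using Fatou's lemma on the left-hand side of (\ref{appr}) we arrive at
\[
\int_{\{\rho>t\}}\Big(\frac43-\frac t\rho\Big)g^3dx\leq\frac13\int_{\{\rho>t\}}\Big[2\Big(1-\frac t\rho\Big)v\,\nabla v\cdot\frac{\nabla\rho}\rho+\frac t\rho\,v^2\,\frac{|\nabla\rho|^2}{\rho^2}\Big]dx .
\]
All integrands here are bounded uniformly in $t$. Letting $t\to0$ we get
\[
\frac43\int_Ug^3dx\leq\frac23\int_Uv\,\nabla v\cdot\frac{\nabla\rho}\rho\,dx .
\]
This is (\ref{key}), because $\nabla\rho/\rho=\nabla\Theta/(3\Theta)$ and $g^3=v^2|\nabla\Theta|^2/(27\Theta^2)$. \hfill$\Box$

\medskip
We shall also use that $\log d=\inf_{y\in\partial\Omega}\log|x-y|$ is a continuous infimum of harmonic functions, hence superharmonic in $\Omega$. Thus
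\begin{equation}\label{logd}
\int_\Omega\nabla\varphi\cdot\frac{\nabla d}d\,dx\geq0
\end{equation}
for every Lipschitz function $\varphi\geq0$ with compact support in $\Omega$.

\medskip\noindent
{\bf\em Proof of Theorem \ref{thm1}.} Let $c=\frac18+10^{-4}$. We assume that $H(\Omega)<c$ and derive a contradiction.

{\em Step 1: a ground state.} Let $f$ map the unit disc $B_1$ conformally onto $\Omega$, and let $U_r=f(B_r)$ for $0<r<1$. We define
\[
\lambda(r)=\inf_{u\in H^1_0(U_r)\setminus\{0\}}\frac{\int_{U_r}|\nabla u|^2dx}{\int_{U_r}u^2d^{-2}dx}\,.
\]
Here and below $d$ is the distance to $\partial\Omega$, not to $\partial U_r$. By conformal invariance, $\lambda(r)$ is the first Dirichlet eigenvalue of $B_1$ with weight $r^2|f'(rz)|^2d(f(rz))^{-2}$. This weight is positive and continuous on $\overline{B_1}$, depends continuously on $r$ in the uniform norm, and tends to $0$ as $r\to0$. Hence $\lambda$ is continuous and $\lambda(r)\to\infty$ as $r\to0$. As $r\to1$ we have $\lambda(r)\to H(\Omega)$. So there is an $r$ with $\lambda(r)=c$.

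Let $U=U_r$ and let $v>0$ be the corresponding eigenfunction. Since $d^{-2}$ is Lipschitz on $\overline U$, we have $v\in C^2(\overline U)$, and by Hopf's lemma $v$ is comparable to $\delta=\dist(\cdot,\partial U)$. The equation $-\Delta v=c\,v/d^2$ gives
\begin{equation}\label{logv}
-\Delta\log v=\frac c{d^2}+\frac{|\nabla v|^2}{v^2}>0 .
\end{equation}
Thus $v$ satisfies (\ref{v}). Let $\Theta$ be given by (\ref{theta}).

{\em Step 2: three integral relations.} We introduce the measure $d\omega=v^2d^{-2}dx$ on $U$ and the quantities
\[
e=\nabla d\,,\qquad\xi=d\,\frac{\nabla v}v\,,\qquad\eta=d\,\frac{\nabla\Theta}\Theta\,,\qquad n=\frac{d\,v^2}\Theta\,.
\]
The function $n$ is positive and locally Lipschitz in $U$. Almost everywhere we have
\begin{equation}\label{gradn}
|e|=1\,,\qquad|\eta|=n\,,\qquad d\,\frac{\nabla n}n=e+2\xi-\eta .
\end{equation}
In this notation Proposition \ref{prop} reads
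\begin{equation}\label{I}
\int_U\Big(2\,\xi\cdot\eta-\frac49n^2\Big)d\omega\geq0 ,
\end{equation}
and the eigenvalue equation gives
\begin{equation}\label{II}
\int_U\big(c-|\xi|^2\big)d\omega=0 .
\end{equation}

For the third relation let $b=b(n)$ and $q=q(n)$ be as in (\ref{bq}), and let $\varphi=v^2b$. Since $n$ is comparable to $1/\delta$, we have $n>2$ near $\partial U$. So $\varphi$ is a non-negative Lipschitz function with compact support in $U$. By (\ref{logd}) and (\ref{logv}),
\[
\int_U\nabla\varphi\cdot\Big(\frac{\nabla d}d+\frac{\nabla v}v\Big)dx\geq\int_Ub\,\big(c+|\xi|^2\big)d\omega .
\]
By (\ref{gradn}) we have $d\,\nabla\varphi=v^2\big[2b\,\xi-q(e+2\xi-\eta)\big]$. Substituting and expanding we obtain
\begin{equation}\label{III}
\int_U\Big(-bc+(b-2q)|\xi|^2+\xi\cdot\big[(2b-3q)e+q\eta\big]+q(\eta\cdot e-1)\Big)d\omega\geq0 .
\end{equation}

{\em Step 3: conclusion.} We add (\ref{I}), (\ref{III}) and three times (\ref{II}). With $F$ as in Lemma \ref{lem:alg} the result is
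\[
\int_U\Big(F(e,\xi,\eta)+(3-b)\big(c-\tfrac18\big)\Big)d\omega\geq0 .
\]
But $b\geq0$, so by Lemma \ref{lem:alg} the integrand is almost everywhere at most
\[
-\frac1{2592}+3\cdot10^{-4}<0 .
\]
This contradiction shows that $H(\Omega)\geq c$. As $c$ does not depend on $\Omega$, we conclude that $H^*\geq c>1/8$. \hfill$\Box$

\section{Weighted $L^p$ inequalities}\label{sec:lp}

{\bf\em Proof of Theorem \ref{thm2}.} Let $k=(\alpha-2)/2\geq0$. Let $\psi$ be a Lipschitz function with compact support in $\Omega$ and write $\psi=d^kw$. Then
\[
\int_\Omega\frac{|\nabla\psi|^2}{d^{2k}}\,dx=\int_\Omega|\nabla w|^2dx+k^2\int_\Omega\frac{w^2}{d^2}\,dx+k\int_\Omega\nabla(w^2)\cdot\frac{\nabla d}d\,dx .
\]
The last term is non-negative by (\ref{logd}), and Theorem \ref{thm1} extends to $w$ by approximation. Therefore
\begin{equation}\label{weighted}
\int_\Omega\frac{|\nabla\psi|^2}{d^{2k}}\,dx\geq\Big(k^2+\frac18\Big)\int_\Omega\frac{\psi^2}{d^{2k+2}}\,dx .
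\end{equation}
Taking $\psi=|u|^{p/2}$ and using H\"older's inequality we find
\begin{align*}
\frac{(\alpha-2)^2+\frac12}{4}\int_\Omega\frac{|u|^p}{d^\alpha}\,dx&\leq\frac{p^2}4\int_\Omega\frac{|u|^{p-2}|\nabla u|^2}{d^{\alpha-2}}\,dx\\
&\leq\frac{p^2}4\Big(\int_\Omega\frac{|u|^p}{d^\alpha}\,dx\Big)^{1-\frac2p}\Big(\int_\Omega\frac{|\nabla u|^p}{d^{\alpha-p}}\,dx\Big)^{\frac2p},
\end{align*}
and the theorem follows. \hfill$\Box$

\section{Rellich inequalities}\label{sec:rellich}

{\bf\em Proof of Theorem \ref{thm3}.} We write $|\nabla^ju|^2=\sum_{i_1,\dots,i_j}(\partial_{i_1}\cdots\partial_{i_j}u)^2$. Integration by parts gives
\[
\int_\Omega|\Delta^{m/2}u|^2dx=\int_\Omega|\nabla^mu|^2dx .
\]
For $0\leq k\leq m-1$ we apply (\ref{weighted}) to each derivative of $u$ of order $m-k-1$ and sum. This yields
\[
\int_\Omega\frac{|\nabla^{m-k}u|^2}{d^{2k}}\,dx\geq\Big(k^2+\frac18\Big)\int_\Omega\frac{|\nabla^{m-k-1}u|^2}{d^{2k+2}}\,dx .
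\]
Combining these $m$ inequalities completes the proof. \hfill$\Box$

\end{document}
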